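\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K_n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Maximal Gaussian surface area of a convex set in an arbitrary norm and the minimax detection radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ball and Nazarov proved that the largest Gaussian surface area of a convex set in $\R^n$ has order $n^{1/4}$. The smallest Euclidean length at which every signal can be detected in standard Gaussian noise has the same order. We show that this coincidence is a general law. For every norm, and indeed for every weight on the normal vectors, the maximal Gaussian surface area of a convex set equals the minimax detection radius up to absolute constants. We also determine the maximum over sets of measure at least $1-\alpha$. Consequences include the optimal anti-concentration inequality for the maximum of a Gaussian vector with given covariance and arbitrary mean, a closed formula for all symmetric norms, and an extension to all norms of Livshyts' theorem on log concave rotation invariant measures.
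\end{abstract}

\section{Introduction}

Let $\gamma$ be the standard Gaussian measure on $\R^n$, let $\varphi$ be its density, and let $Z$ be a random vector with law $\gamma$. By $\K$ we denote the family of closed convex sets with nonempty interior. A \emph{weight} is a Borel function $w:\R^n\to[0,\infty)$, not identically zero, such that $w(t\xi)=tw(\xi)$ for $t\ge0$. We study the quantities
\begin{equation}\label{def}
\gamma_w(\partial Q)=\int_{\partial Q}w(\nu_x)\varphi(x)\,d\sigma(x),\qquad \Gamma(w)=\sup_{Q\in\K}\gamma_w(\partial Q),
\end{equation}
where $\sigma$ is the surface measure and $\nu_x$ is the outer unit normal, which is unique for $\sigma$-almost every $x$.

For $w=|\cdot|$ we get the usual Gaussian surface area $\gamma(\partial Q)$. If $w$ is the support function of a convex body $B$, we get the rate of growth of $\gamma(Q+\varepsilon B)$ at $\varepsilon=0$. After a linear change of variables, this covers every nondegenerate Gaussian measure on every finite dimensional normed space. If $w$ is, on the unit sphere, the indicator of a set $T$, we get the area of the part of $\partial Q$ with normals in $T$.

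Ball \cite{ball} proved that $\Gamma(|\cdot|)\le4n^{1/4}$. Nazarov \cite{naz} showed that this order is correct, and treated arbitrary covariances, that is, all Euclidean norms $w$. The constants were improved in \cite{raic,IX}; see also \cite{NP}. Nazarov also proved the bound $\sqrt{2\log N}+2$ for polyhedra with $N$ facets (see \cite{KOS}). This is an anti-concentration inequality for maxima of Gaussian vectors, a subject developed further in \cite{CCK,gies,vij,intr}.

Livshyts \cite{L1,L2} asked how the maximal surface area is expressed through natural characteristics of the measure. For a log concave rotation invariant measure she found the answer
\begin{equation}\label{liv}
\frac{\sqrt n}{\sqrt{\E|X|}\,\sqrt[4]{\Var|X|}},
\end{equation}
where $X$ has the given law. Among all isotropic log concave measures, the worst case is now known to have order $n$; see \cite{L3,BGHT,EGT}.

These results leave open what determines $\Gamma(w)$ for a general $w$, even for the Gaussian measure. The answer turns out to be a classical quantity from statistics. One observes $Z+\xi$ and has to decide whether $\xi=0$. A \emph{test} is a Borel function $\phi:\R^n\to[0,1]$. For $0<\alpha\le\frac15$, the \emph{minimax detection radius} $\rho_\alpha(w)$ is the infimum of those $r>0$ for which some test satisfies
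\begin{equation}\label{test}
\E\phi(Z)\le\alpha,\qquad \E\phi(Z+\xi)\ge\tfrac12\quad\text{whenever }w(\xi)\ge r .
\end{equation}
We put $\rho(w)=\rho_{1/5}(w)$. This radius has been computed for many weights, beginning with the work of Ingster; in particular $\rho(|\cdot|)$ has order $n^{1/4}$. We refer to \cite{IS,baraud}, and to \cite{ABDL,APV} for general sets of directions.

Throughout, $a\precsim b$ means $a\le Cb$ with an absolute constant $C$, and $a\approx b$ means $a\precsim b\precsim a$. Our main result is the following.

\begin{theorem}\label{main}
For every $n\ge1$ and every weight $w$ on $\R^n$,
$$\Gamma(w)\approx\rho(w).$$
Moreover, for every $0<\alpha\le\frac15$,
$$\sup\{\gamma_w(\partial Q):\ Q\in\K,\ \gamma(Q)\ge1-\alpha\}\approx\alpha\,\rho_\alpha(w).$$
Both lower bounds hold already for polyhedra whose facet normals lie in $\{w>0\}$.
\end{theorem}

Thus every test gives a reverse isoperimetric inequality, and up to a constant there are no others. We state three consequences. The first identifies the best anti-concentration bound for a Gaussian maximum that depends on the covariance only.

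\begin{corollary}\label{maxima}
Let $T\subset\R^n\setminus\{0\}$ be finite and $X_t=\ip tZ$. Let $\lambda(T)$ be the infimum of those $\lambda>0$ for which some test has $\E\phi(Z)\le\frac15$ and $\E\phi(Z+st)\ge\frac12$ for all $t\in T$, $s\ge\lambda$. Then
$$\sup_{m\in\R^T}\ \sup_{u\in\R,\ \varepsilon>0}\ \frac1\varepsilon\,\PP\Big(u<\max_{t\in T}(X_t+m_t)\le u+\varepsilon\Big)\approx\lambda(T).$$
\end{corollary}

The second contains both Ball's bound ($N=1$) and Nazarov's bound for polyhedra ($d=1$). By a \emph{$d$-cylinder} we mean a closed convex set invariant under translations by a subspace of codimension at most $d$.

\begin{corollary}\label{cyl}
If $Q\in\K$ is an intersection of $N$ $d$-cylinders, then
$$\gamma(\partial Q)\precsim(d\log 2N)^{1/4}+(\log2N)^{1/2}.$$
If also $\gamma(Q)\ge1-\alpha$, where $0<\alpha\le\frac15$, then
$$\gamma(\partial Q)\precsim\alpha\Big(d\log\frac N\alpha\Big)^{1/4}+\alpha\Big(\log\frac N\alpha\Big)^{1/2}.$$
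Both estimates are sharp up to absolute constants when $n\ge Nd$.
\end{corollary}

For $N=d$ the first estimate is of order $(d\log d)^{1/4}$. In that case Ball's theorem in the span of the normals, or a bound by the Gaussian width of the set of normals, gives only $\sqrt d$.

\begin{corollary}\label{sym}
If $w$ is invariant under permutations and sign changes of the coordinates, then
$$\Gamma(w)\approx\sup\Big\{w(\xi):\ \sum_{i=1}^n\big(e^{\xi_i^2}-1\big)\le\sqrt n\Big\}.$$
In particular, for $n\ge2$,
$$\Gamma(\|\cdot\|_p)\approx\begin{cases}n^{1/p-1/4},&1\le p\le2,\\ \sqrt p\,n^{1/(2p)},&2\le p\le\log n,\\ \sqrt{\log n},&p\ge\max(2,\log n).\end{cases}$$
Also, the largest Gaussian surface area of a convex set whose normals have at most $s$ nonzero coordinates, $1\le s\le n$, has order $\sqrt{s\log(1+\sqrt n/s)}$.
\end{corollary}

For a measure $\mu$ with density $f$, define $\mu_w(\partial Q)$ and $\Gamma_\mu(w)$ by (\ref{def}) with $f$ in place of $\varphi$. The Gaussian result transfers to the measures considered in \cite{L2}.

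\begin{theorem}\label{rot}
Let $n\ge2$, and let $X$ have a log concave rotation invariant law $\mu$ on $\R^n$. Put $R=\E|X|$ and $D=\sqrt{\Var|X|}$. Then for every nonzero seminorm $w$,
$$\frac{\sqrt n}{R}\,\rho(w)+\frac{\E w(Z)}{\sqrt{RD}}\ \precsim\ \Gamma_\mu(w)\ \precsim\ \frac{n^{1/4}}{\sqrt{RD}}\,\rho(w).$$
\end{theorem}

For $w=|\cdot|$ both sides have the order (\ref{liv}), so Theorem \ref{rot} contains the main theorem of \cite{L2}. The two sides also match for all $\mu$ when $w=\|\cdot\|_p$ with $1\le p\le2$. They match for all $w$ when $D$ has order $R/\sqrt n$, as it does for the densities $C_{n,p}e^{-|x|^p/p}$ with fixed $p\ge1$.

The lower bound in Theorem \ref{main} comes from a variant of Nazarov's random polytope, with normals taken from a least favourable prior. The main work is in the upper bound. Ball and Nazarov move the boundary along normals and along rays from the origin, and this choice is tied to the Euclidean norm. We construct the motion from a test instead. It takes place in $\R^{2n}$, along a vector field which is Hamiltonian up to a scalar factor. Earlier uses of testing to bound fluctuations from below include Chatterjee's method \cite{chat}, which rests on perturbations of the noise that cannot be detected. Our upper bound uses the opposite information, namely that certain shifts can be detected.

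Section 2 contains three preliminary lemmas. In Section 3 we reduce the upper bound to an inequality for a pair of convex sets, and we prove that inequality in Section 4. Section 5 gives the lower bound. Theorem \ref{rot} is proved in Section 6, and the corollaries in Section 7.

\section{Some definitions and lemmas}

We write $\Phi$ and $\varphi_1$ for the standard normal distribution function and density on the line, and $\gamma_{2n}=\gamma\otimes\gamma$. Points of $\R^{2n}$ are written $p=(x,z)$. The gauge of a convex set $B$ containing the origin in its interior is $\|\xi\|_B=\inf\{\lambda>0:\xi/\lambda\in B\}$. We do not assume that $B$ is symmetric.

We use Gaussian concentration in two forms \cite{led}. If $G$ is $1$-Lipschitz and $s\ge0$, then $\PP(G(Z)\ge\E G(Z)+s)\le e^{-s^2/2}$. If in addition $\PP(G(Z)\le0)\ge\frac12$, then $\PP(G(Z)>s)\le\Phi(-s)$.

\begin{lemma}\label{gA}
Let $A$ be convex with $0<\gamma(A)<1$. Then $g_A(y)=\Phi^{-1}(\gamma(A-y))$ is smooth, concave and $1$-Lipschitz.
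\end{lemma}

\noindent\textbf{Proof.} Smoothness is clear. Ehrhard's inequality \cite{ehr} says that $\Phi^{-1}\circ\gamma$ is concave with respect to Minkowski combinations of convex sets. Applied to translates of $A$, it gives the concavity. For a unit vector $u$,
$$|\partial_u\gamma(A-y)|=\Big|\int_{A-y}\ip xu\,d\gamma\Big|\le\varphi_1(g_A(y)),$$
because among sets of given measure the integral is extremal for half spaces. Hence $|\nabla g_A|\le1$. $\square$

\medskip
The next lemma is the only place in the upper bound where the convexity of $Q$ is used. Its last step is the ``normal'' coordinate system of \cite{naz}.

\begin{lemma}\label{div}
Let $O\subset\R^{2n}$ be open, and let $\chi\ge0$ be a Lipschitz function with compact support in $O$. On $O\times(\R^n\setminus\{0\})$ consider
\begin{itemize}
\item a $C^2$ function $N(p,\xi)\ge0$, convex and positively $1$-homogeneous in $\xi$;
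\item a $C^1$ map $V(p,\xi)\in\R^{2n}$ whose first $n$ components form the vector $\nabla_\xi N$.
\end{itemize}
Suppose that $K\ge0$ and that, for almost every $p$ and all unit vectors $\xi$,
$$\ip{\chi V}{p}-\dv_p(\chi V)\le K(p).$$
Then for every $Q\in\K$,
$$\int_{\partial Q}\int_{\R^n}\chi(x,z)N((x,z),\nu_x)\,d\gamma(z)\,\varphi(x)\,d\sigma(x)\le\int_{Q^c\times\R^n}K\,d\gamma_{2n}.$$
\end{lemma}

\noindent\textbf{Proof.} Let $\delta(x)$ be the distance from $x$ to $Q$. This function is convex, and outside $Q$ its gradient is a locally Lipschitz unit vector field. For $x\notin Q$ put $W(p)=\chi(p)V(p,\nabla\delta(x))$. Almost everywhere,
$$\dv W=\dv_p(\chi V)+\chi\tr\big(\nabla^2_\xi N\,\nabla^2\delta\big)\ge\dv_p(\chi V),$$
since both matrices are positive semidefinite.

Let $\Psi(x)=\min\{1,(\delta(x)/\varepsilon-1)_+\}$. The field $\Psi W$ is Lipschitz and compactly supported, so Gaussian integration by parts gives
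$$\int\ip{\nabla\Psi}{W}\,d\gamma_{2n}=\int\Psi\,\big(\ip Wp-\dv W\big)\,d\gamma_{2n}\le\int_{Q^c\times\R^n}K\,d\gamma_{2n}.$$
Put $u(x,\xi)=\varphi(x)\int\chi N\,d\gamma(z)$, which is continuous and nonnegative. By the identity $\ip{\xi}{\nabla_\xi N}=N$ and the coarea formula, the left hand side equals
$$\frac1\varepsilon\int_\varepsilon^{2\varepsilon}\int_{\{\delta=s\}}u(x,\nabla\delta(x))\,d\sigma(x)\,ds.$$
The nearest point projection from $\{\delta=s\}$ onto $\partial Q$ is $1$-Lipschitz and sends $y+s\nu_y$ to $y$. Hence the inner integral is at least $\int_{\partial Q}u(y+s\nu_y,\nu_y)\,d\sigma(y)$. Let $\varepsilon\to0$ and apply Fatou's lemma. $\square$

\medskip
The last lemma describes a version of the random construction of \cite{naz}. Let $\mu$ have a density $f$. Fix nonzero vectors $\xi_1,\dots,\xi_m$ and positive numbers $a_1,\dots,a_m$. Let $E_1,\dots,E_m$ be independent standard exponential random variables, and set
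\begin{equation}\label{poly}
\lambda_j(x)=a_je^{\ip{\xi_j}x},\qquad\Lambda=\sum_j\lambda_j,\qquad H_j=\{\lambda_j\le E_j\},\qquad Q=\bigcap_jH_j .
\end{equation}
Let $p_j=w(\xi_j/|\xi_j|)\int_{Q\cap\partial H_j}f\,d\sigma$. Almost surely the hyperplanes $\partial H_j$ are distinct. Then $\sum_jp_j=\mu_w(\partial Q)$ if $Q$ has interior points, and $\sum_j p_j=0$ otherwise.

\begin{lemma}\label{random}
Let $B$ be an event which depends only on $(E_i)_{i\ne j}$ and is increasing in these variables. Then
$$\E[p_j1_B]\ge\PP(B)\,w(\xi_j)\int\lambda_je^{-\Lambda}\,d\mu .$$
\end{lemma}

\noindent\textbf{Proof.} Integrate in $E_j$, using the coarea formula and $|\nabla\lambda_j|=|\xi_j|\lambda_j$. This gives
$$\E[p_j1_B]=w(\xi_j)\int\lambda_j(x)e^{-\lambda_j(x)}\,\PP\big(B,\ E_i\ge\lambda_i(x)\text{ for all }i\ne j\big)\,d\mu(x).$$
Conditioned on $E_i\ge\lambda_i(x)$, the variable $E_i$ has the law of $\lambda_i(x)+E_i$. As $B$ is increasing, the probability above is at least $\PP(B)\prod_{i\ne j}e^{-\lambda_i(x)}$. $\square$

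\section{Connections to Statistics}

Fix $0<\alpha\le\frac15$. For a finite set $\Xi\subset\R^n\setminus\{0\}$ put
$$\beta(\Xi)=\max_{\E\phi(Z)\le\alpha}\ \min_{\xi\in\Xi}\E\phi(Z+\xi).$$
The tests with $\E\phi(Z)\le\alpha$ form a convex weak$^*$ compact subset of $L^\infty(\gamma)$. Therefore the maximum is attained, and a test satisfying (\ref{test}) exists if and only if $\beta(\Xi)\ge\frac12$ for every finite $\Xi\subset\{w\ge r\}$.

That optimal tests have convex acceptance regions is a classical observation of Birnbaum \cite{birn}. We need the following form of it.

\begin{lemma}\label{convextest}
There are a probability vector $(\pi_\xi)_{\xi\in\Xi}$ and a number $c>0$ such that the function
$$L(x)=\sum_{\xi\in\Xi}\pi_\xi\,e^{\ip\xi x-|\xi|^2/2}$$
and the convex set $A=\{L\le c\}$ satisfy
$$\gamma(A)=1-\alpha,\qquad\int_{A^c}L\,d\gamma=\beta(\Xi),\qquad\gamma(A-\xi)\le1-\beta(\Xi)\quad(\xi\in\Xi).$$
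\end{lemma}

\noindent\textbf{Proof.} By the minimax theorem, the bilinear function $\sum_\xi\pi_\xi\E\phi(Z+\xi)=\int\phi L\,d\gamma$ has a saddle point $(\phi,\pi)$, with value $\beta(\Xi)$. Thus $\E\phi(Z+\xi)\ge\beta(\Xi)$ on $\Xi$, and $\phi$ maximizes $\int\phi L\,d\gamma$ subject to $\int\phi\,d\gamma\le\alpha$. The function $L$ is positive, real analytic and nonconstant, so its level sets have measure zero. By the Neyman--Pearson lemma, $\phi=1_{\{L>c\}}$ almost everywhere, where $\gamma(L>c)=\alpha$. $\square$

\medskip
For the examples we recall Ingster's second moment argument \cite{IS}.

\begin{lemma}\label{ingster}
Let $\xi,\xi'$ be independent copies of a finitely valued random vector with $w(\xi)\ge r$. If $\E e^{\ip{\xi}{\xi'}}\le1+\frac1{20\alpha}$, then $\rho_\alpha(w)\ge r$.
\end{lemma}

\noindent\textbf{Proof.} Let $L(x)=\E e^{\ip\xi x-|\xi|^2/2}$, so that $\int(L-1)^2d\gamma=\E e^{\ip\xi{\xi'}}-1$. If $\int\phi\,d\gamma\le\alpha$, then the Cauchy--Schwarz inequality gives $\int\phi L\,d\gamma\le\alpha+\sqrt{1/20}<\frac12$. $\square$

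\medskip
We can now restate the upper bound geometrically. For a convex set $A$ with $\gamma(A)>\frac34$ define
$$A^\sharp=\{\xi\in\R^n:\ \gamma(A-\xi)\ge\tfrac35\}.$$
These are the shifts which $A$ does not notice. By Lemma \ref{gA}, $A^\sharp$ is convex and contains a neighbourhood of the origin.

\begin{theorem}\label{pair}
For all $A,Q\in\K$ with $\gamma(A)>\frac34$,
$$\int_{\partial Q}\|\nu_x\|_{A^\sharp}\,\varphi(x)\,d\sigma(x)\precsim\gamma(Q^c)+\gamma(A^c).$$
\end{theorem}

If $A$ is a ball of measure $\frac45$, then $A^\sharp$ is a ball with radius of order $n^{1/4}$, and Theorem \ref{pair} becomes Ball's theorem.

\medskip
\noindent\textbf{Proof of the upper bounds in Theorem \ref{main}, given Theorem \ref{pair}.} Let $r>\rho_\alpha(w)$. Choose finite sets $\Xi_1\subset\Xi_2\subset\dots$ whose union is a dense subset of $\{w\ge r\}$. Lemma \ref{convextest} gives convex sets $A_m$ with $\gamma(A_m)=1-\alpha$ and $\gamma(A_m-\xi)\le\frac12$ on $\Xi_m$.

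The functions $\xi\mapsto\gamma(A_m-\xi)$ are $1$-Lipschitz. So every $\xi$ with $w(\xi)\ge r$ lies outside $A_m^\sharp$ for all large $m$. By homogeneity, $w(u)\le r\liminf_m\|u\|_{A_m^\sharp}$ for all $u$. Fatou's lemma and Theorem \ref{pair} now yield
$$\gamma_w(\partial Q)\precsim r\,(\gamma(Q^c)+\alpha).$$
This gives the second upper bound, and with $\alpha=\frac15$ it gives the first. $\square$

\section{Upper bound}

In this section we prove Theorem \ref{pair}. Let $G:\R^n\to\R$ be smooth, convex and $1$-Lipschitz, with $G(y)\to\infty$ as $|y|\to\infty$. It will be built from $A$ in Subsection 4.3. When $G(z)<t$, we write $\|\xi\|_{z,t}$ for the gauge of $\{G\le t\}-z$. So $1/\|\xi\|_{z,t}$ is the time at which the ray $z+s\xi$ leaves $\{G\le t\}$.

We connect $z$ with $x$ by the rotation of Maurey and Pisier \cite{pis}:
$$x_\theta=x\sin\theta+z\cos\theta,\qquad M(x,z)=\max_{0\le\theta\le3/4}G(x_\theta).$$
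The function $M$ is $1$-Lipschitz on $\R^{2n}$. It tends to infinity at infinity, since $(x,z)\mapsto(x_0,x_{3/4})$ is a linear isomorphism. The key estimate is the following.

\begin{proposition}\label{key}
Let $t\in\R$, and let $\chi\ge0$ be a Lipschitz function on $\R^{2n}$ which vanishes on $\{M\ge t-1\}$. Then for every $Q\in\K$,
$$\int_{\partial Q}\int_{\R^n}\chi(x,z)\,\|\nu_x\|_{z,t}\,d\gamma(z)\,\varphi(x)\,d\sigma(x)\le\int_{Q^c\times\R^n}(9\chi+|\nabla\chi|)\,d\gamma_{2n}.$$
\end{proposition}

\subsection{A family of gauges}

Fix $k>0$; later $k\to\infty$. Put $h=k(G-t)_+^4$, and for $a\in[\frac14,\frac34]$ define
$$U_a(x,z)=\int_0^ah(x_\theta)\,d\theta .$$
This is a convex function on $\R^{2n}$ which vanishes on $\{M\le t\}$. It is $C^3$ jointly in $(a,x,z)$.

Let $O=\{M<t\}$, $p=(x,z)\in O$ and $\xi\ne0$. The function $s\mapsto U_a(x,z+s\xi)$ is convex, vanishes at $0$, and tends to infinity. Hence there is a unique number $F=F_a(p,\xi)>0$ such that
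\begin{equation}\label{F}
U_a(x,z+\xi/F)=1 .
\end{equation}
As a function of $\xi$, $F_a$ is the gauge of $\{\eta:U_a(x,z+\eta)\le1\}$, so it is convex and positively $1$-homogeneous. We denote the generator of the rotation by
$$\mathcal R=\ip x{\nabla_z}-\ip z{\nabla_x}.$$

\begin{lemma}\label{three}
The function $F$ is $C^3$ in $(a,p,\xi)$ and has the following properties:
\begin{enumerate}
\item[(i)] $F\,\nabla_\xi F=\nabla_zF$;
\item[(ii)] $|\nabla_pF|\le F$ whenever $M(p)\le t-1$;
\item[(iii)] $\mathcal RF\le\partial_aF+F$.
\end{enumerate}
\end{lemma}

Property (i) is Okada's equation for the Funk metric of a convex set \cite{okada}.

\medskip
\noindent\textbf{Proof.} Put $q=(x,z+\xi/F)$ and $q_\theta=x_\theta+\xi\cos\theta/F$. Write $\nabla U_a(q)=P=(P_x,P_z)$, so that
$$P_x=\int_0^a\sin\theta\,\nabla h(q_\theta)\,d\theta,\qquad P_z=\int_0^a\cos\theta\,\nabla h(q_\theta)\,d\theta .$$
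Let $\kappa=\ip P{q-p}=\ip{P_z}\xi/F$. By convexity, $\kappa\ge U_a(q)-U_a(p)=1$. The derivative of the left side of (\ref{F}) in $F$ equals $-\kappa/F\ne0$. The implicit function theorem gives the smoothness of $F$, together with
\begin{equation}\label{der}
\nabla_pF=\frac F\kappa\,P,\qquad\nabla_\xi F=\frac1\kappa\,P_z,\qquad\partial_aF=\frac F\kappa\,h(q_a).
\end{equation}
This proves (i).

If $M(p)\le t-1$ and $|e|\le1$, then $M(p+e)\le t$. By convexity,
$$0=U_a(p+e)\ge U_a(q)+\ip P{p+e-q}=1+\ip Pe-\kappa .$$
Hence $|P|\le\kappa$, which is (ii).

For (iii), note that $\frac d{d\theta}q_\theta=x\cos\theta-(z+\xi/F)\sin\theta$. Integrating $\frac d{d\theta}h(q_\theta)$ over $[0,a]$, we obtain
$$\ip x{P_z}-\ip z{P_x}=h(q_a)-h(q_0)+\ip\xi{P_x}/F .$$
For $0\le\theta\le a$ the convex function $s\mapsto h(x_\theta+s\xi)$ takes its minimal value $0$ at $s=0$. Therefore $\ip{\nabla h(q_\theta)}\xi\ge0$. Since $\sin\theta\le\cos\theta$ on $[0,\frac34]$, it follows that $\ip\xi{P_x}\le\ip\xi{P_z}=\kappa F$. As $h(q_0)\ge0$, we conclude from (\ref{der}) that
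$$\mathcal RF=\frac F\kappa\big(\ip x{P_z}-\ip z{P_x}\big)\le\frac F\kappa\big(h(q_a)+\kappa\big)=\partial_aF+F.\qquad\square$$

\subsection{The vector field}

We remove the term $\partial_aF$ by averaging in $a$. Let $\omega(a)=24(\frac34-a)^2$ on $[\frac14,\frac34]$. Then
$$\int\omega=1,\qquad\omega(\tfrac34)=0,\qquad\int\frac{(\omega')^2}{\omega}=48 .$$
Define
$$N_1=\int F_a\,\omega(a)\,da,\qquad N_2=\Big(\int F_a^2\,\omega(a)\,da\Big)^{1/2},\qquad V=\frac1{N_2}\big(\nabla_zN_1,\,-\nabla_xN_1\big).$$
Clearly $0<N_1\le N_2$, and $N_2$ is convex and positively $1$-homogeneous in $\xi$. By (i),
$$N_2\nabla_\xi N_2=\int F_a\nabla_\xi F_a\,\omega\,da=\nabla_zN_1 .$$
So the first $n$ components of $V$ form the vector $\nabla_\xi N_2$, as Lemma \ref{div} requires.

By (iii), integration by parts and the Cauchy--Schwarz inequality,
$$\mathcal RN_1\le-\omega(\tfrac14)F_{1/4}+\int|\omega'|F_a\,da+N_1\le(\sqrt{48}+1)N_2\le8N_2 .$$
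This means that $\ip Vp=\mathcal RN_1/N_2\le8$.

On $\{M\le t-1\}$, property (ii) gives $|\nabla_pN_1|\le N_2$ and $|\nabla_pN_2|\le N_2$. The Hamiltonian field $(\nabla_zN_1,-\nabla_xN_1)$ has zero divergence in $p$. Consequently
$$|\dv_p(\chi V)|\le\Big|\nabla_p\frac\chi{N_2}\Big|\,|\nabla_pN_1|\le|\nabla\chi|+\chi$$
almost everywhere. The support of $\chi$ is a compact subset of $O$. So Lemma \ref{div} applies with $N=N_2$ and $K=9\chi+|\nabla\chi|$, and the resulting bound does not depend on $k$.

It remains to let $k\to\infty$. Let $p\in O$ and $0<\lambda<\|\xi\|_{z,t}$, so that $G(z+\xi/\lambda)>t$. By continuity, $G(x_\theta+\xi\cos\theta/\lambda)>t$ for small $\theta>0$. Hence, for large $k$ and all $a$,
$$U_a(x,z+\xi/\lambda)\ge U_{1/4}(x,z+\xi/\lambda)>1 .$$
For such $k$ we have $F_a>\lambda$ for all $a$, and so $N_2>\lambda$. Thus $\liminf_kN_2(p,\xi)\ge\|\xi\|_{z,t}$, and Fatou's lemma completes the proof of Proposition \ref{key}. $\square$

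\subsection{Proof of Theorem \ref{pair}}

Replacing $A$ by its intersection with a large ball increases $\|\cdot\|_{A^\sharp}$ and changes $\gamma(A^c)$ arbitrarily little. So we may assume that $A$ is bounded. Put $\alpha=\gamma(A^c)\in(0,\frac14)$ and
$$G(y)=-\Phi^{-1}\big(\gamma(\sqrt2A-y)\big).$$
By Lemma \ref{gA} and the boundedness of $A$, this function has all the properties assumed above. The sum of two independent copies of $Z$ has the law of $\sqrt2Z$, so
\begin{equation}\label{smooth}
\E\,\Phi\big(-G(Z+\sqrt2\,\xi)\big)=\gamma(A-\xi)\qquad(\xi\in\R^n).
\end{equation}

\medskip
\noindent\textbf{Step 1: the size of $M$.} For $\xi=0$, (\ref{smooth}) reads $\E\Phi(G(Z))=\alpha$. Hence $\PP(G(Z)\le0)\ge1-2\alpha\ge\frac12$, and by concentration $\E G(Z)\le\int_0^\infty\Phi(-s)\,ds=1/\sqrt{2\pi}$. Under $\gamma_{2n}$, the vectors $x_\theta$ and $\dot x_\theta=\frac d{d\theta}x_\theta$ are independent standard Gaussians. Therefore
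$$\int M\,d\gamma_{2n}\le\E G(Z)+\int_0^{3/4}\!\!\int|\ip{\nabla G(x_\theta)}{\dot x_\theta}|\,d\gamma_{2n}\,d\theta\le\frac1{\sqrt{2\pi}}+\frac34\sqrt{\frac2\pi}\le1 .$$
With $s_0=1+\sqrt{2\log(1/\alpha)}$, concentration gives
\begin{equation}\label{tail}
\gamma_{2n}(M\ge s_0+j)\le\alpha e^{-j^2/2}\qquad(j\ge0).
\end{equation}

\medskip
\noindent\textbf{Step 2: summing over the levels of $M$.} Let $\chi_0=\min\{1,(s_0+1-M)_+\}$, and let $\chi_j=(1-|M-s_0-j|)_+$ for $j\ge1$. These functions are $1$-Lipschitz and add up to $1$. Put $t=s_0+2$. Proposition \ref{key} applies to $\chi_j$ at the level $t+j$.

If $G(z)\le0$ and $G(z+\eta)\le t+j$, then $G(z+\frac t{t+j}\eta)\le t$ by convexity. So for $G(z)\le 0$ we have $\|\xi\|_{z,t}\le(1+j)\|\xi\|_{z,t+j}$. For $j\ge1$, the function $\chi_j$ is supported in $\{M\ge s_0+j-1\}$. Summing over $j$ and using (\ref{tail}), we obtain
\begin{equation}\label{sum}
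\int_{\partial Q}\int_{\{G\le0\}}\|\nu_x\|_{z,t}\,d\gamma(z)\,\varphi(x)\,d\sigma(x)\le10\,\gamma(Q^c)+10\,\alpha\sum_{j\ge1}(1+j)e^{-(j-1)^2/2}.
\end{equation}

\medskip
\noindent\textbf{Step 3: comparison of the gauges.} Let $b=g_A(0)=\Phi^{-1}(1-\alpha)$, so that $b>\frac23$. From $\alpha\ge\varphi_1(b+1)$ we get $\sqrt{2\log(1/\alpha)}\le b+2$, whence $t+2\le b+7\le12b$.

Let $\|\xi\|_{A^\sharp}=1$. Then $g_A(\xi)=\Phi^{-1}(\frac35)<b/2$. By the concavity of $g_A$,
$$g_A(26\xi)\le b-13b\le-(t+2).$$
Now (\ref{smooth}) and Markov's inequality give
$$\PP\big(G(Z+26\sqrt2\,\xi)\le t\big)\le\frac{\Phi(-t-2)}{\Phi(-t)}\le e^{-2}<\frac14 .$$
So with probability at least $\frac14$ we have both $G(Z)\le0$ and $G(Z+26\sqrt2\,\xi)>t$. On this event $\|\xi\|_{Z,t}\ge\frac1{40}$. By homogeneity,
$$\int_{\{G\le0\}}\|u\|_{z,t}\,d\gamma(z)\ge\frac1{160}\|u\|_{A^\sharp}\qquad(u\in\R^n).$$
Together with (\ref{sum}), this proves Theorem \ref{pair}. $\square$

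\section{Lower bound}

Fix $0<\alpha\le\frac15$. Let $\Gamma'$ be the supremum of $\gamma_w(\partial Q)$ over polyhedra $Q$ with $\gamma(Q)\ge1-\alpha$ and facet normals in $\{w>0\}$. We shall prove that
\begin{equation}\label{low}
\Gamma'\ge\frac{\alpha\,\rho_\alpha(w)}{30}.
\end{equation}
This implies both lower bounds in Theorem \ref{main}. We may assume that $\Gamma'<\infty$.

Let $0<r<\rho_\alpha(w)$. There is a finite set $\Xi\subset\{w\ge r\}$ with $\beta(\Xi)<\frac12$. Take $\pi$, $L$, $c$ and $A$ from Lemma \ref{convextest}. Then
$$c\,\alpha\le\int_{A^c}L\,d\gamma<\frac12,\qquad\int_AL\,d\gamma>\frac12 .$$
Let $\xi_1,\dots,\xi_m$ be the points of $\Xi$ with $\pi_{\xi_j}>0$. Consider the random polyhedron (\ref{poly}) with $\mu=\gamma$ and $a_j=\frac\alpha4\pi_{\xi_j}e^{-|\xi_j|^2/2}$. Then $\Lambda=\frac\alpha4L$, which is at most $\frac18$ on $A$. Hence
\begin{equation}\label{mass}
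\int\Lambda e^{-\Lambda}\,d\gamma\ge e^{-1/8}\,\frac\alpha8\ge\frac\alpha{10}.
\end{equation}

We also have to control the measure of $Q$. Put $q_j=\gamma(H_j^c)$. This is a decreasing function of $E_j$, and
$$\E\sum_jq_j=\sum_j\int(1-e^{-\lambda_j})\,d\gamma\le\frac\alpha4 .$$
The event $B_j=\{\sum_{i\ne j}q_i\le\alpha/2\}$ is increasing and has probability at least $\frac12$. By Lemma \ref{random} and (\ref{mass}),
\begin{equation}\label{good}
\E\sum_jp_j1_{B_j}\ge\frac{r\alpha}{20}.
\end{equation}
If for some $j$ the event $B_j$ occurs and $q_j\le\alpha/2$, then $\gamma(Q)\ge1-\alpha$, and so $\sum_ip_i\le\Gamma'$. Thus in every case
\begin{equation}\label{split}
\sum_jp_j1_{B_j}\le\Gamma'+\sum_jp_j1_{\{q_j>\alpha/2\}} .
\end{equation}

Let $I=\varphi_1\circ\Phi^{-1}$. This function is concave, vanishes at $0$, and increases on $[0,\frac12]$. A half space with unit normal $u$ whose complement has measure $q$ has weighted surface area $w(u)I(q)$. In particular, $w(u_j)I(\alpha)\le\Gamma'$ for $u_j=\xi_j/|\xi_j|$. If $q_j>\alpha/2$, then
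$$p_j\le w(u_j)I(q_j)\le\frac{2q_j}\alpha\,w(u_j)I(\alpha/2)\le\frac{2q_j}\alpha\,\Gamma' .$$
So the last sum in (\ref{split}) has expectation at most $\Gamma'/2$. Comparing with (\ref{good}), we get $\frac32\Gamma'\ge r\alpha/20$. This proves (\ref{low}) and completes the proof of Theorem \ref{main}. $\square$

\section{Rotation invariant measures}

Here we prove Theorem \ref{rot}. By Theorem \ref{main}, we may replace $\rho(w)$ by $\Gamma(w)$. For a random vector $Y$ we write $\Gamma_Y$ for $\Gamma_{\mu}$ with $\mu$ the law of $Y$. Note that $\Gamma_{sY}(w)=\Gamma_Y(w)/s$ for $s>0$.

Write the density of $\mu$ as $f(x)=e^{-\psi(|x|)}$, where $\psi$ is convex and nondecreasing. The density $g$ of $|X|$ is proportional to $t^{n-1}e^{-\psi(t)}$ and is log concave. We use two known facts. First, the sequence $\frac1{k!}\int_0^\infty t^ke^{-\psi(t)}dt$ is log concave \cite{bor,bob}. This gives
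\begin{equation}\label{mom}
D^2\le\frac{R^2}n,\qquad\E|X|^{-1}\le\frac2R,\qquad R^2\,\E|X|^{-2}\le\frac{n^2}{(n-1)(n-2)}\quad(n\ge3).
\end{equation}
Second, $\frac1{8D}\le g(R)\le\sup g\le\frac1D$ by \cite[Lemma 5.5]{LV}. As $\psi$ is nondecreasing, $1\ge\int_0^Rg\ge Rg(R)/n$. Hence $D\ge R/(8n)$.

\subsection{The upper estimate}

We dominate $\mu$ by a mixture of flattened Gaussian measures. Put
$$\varepsilon=\frac D{10R}\in\Big[\frac1{80n},\frac1{10\sqrt n}\Big],\qquad\tau=\frac{\sqrt\varepsilon}{n^{1/4}}>\varepsilon .$$
Let $\theta$ be uniform on the unit sphere and independent of $Z$. Set $T_\theta=\tau\,\mathrm{Id}+(\varepsilon-\tau)\,\theta\otimes\theta$ and $Y=\theta+T_\theta Z$.

For fixed $\theta$, a change of variables shows that the maximal weighted surface area for the law of $Y$ is $\Gamma(w\circ T_\theta^{-1})$. We have
$$w(T_\theta^{-1}\xi)\le\tau^{-1}w(\xi)+\varepsilon^{-1}w(\theta)\,|\ip\xi\theta| .$$
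Also $\Gamma(|\ip\cdot\theta|)\le2\varphi_1(0)\le1$, since almost every line parallel to $\theta$ meets the boundary of a convex set at most twice. Thus $\Gamma_Y(w)\le\tau^{-1}\Gamma(w)+\varepsilon^{-1}\E w(\theta)$.

Averaging over the rotations of a convex set shows that $\Gamma(w)\ge\E w(\theta)\,\Gamma(|\cdot|)$, and $\Gamma(|\cdot|)\approx n^{1/4}$. Since $\varepsilon^{-1}n^{-1/4}=\tau^{-1}(\varepsilon n)^{-1/2}\precsim\tau^{-1}$, we obtain
\begin{equation}\label{GY}
\Gamma_Y(w)\precsim\Gamma(w)/\tau .
\end{equation}

The vector $Y$ has a continuous rotation invariant density. Its squared norm has the law of $(1+\varepsilon Z_1)^2+S$, where $S=\tau^2(Z_2^2+\dots+Z_n^2)$. Let $r_0^2=1+\E S\in[1,1.1]$. By Chebyshev's inequality, $|S-\E S|\le2\varepsilon$ with probability at least $\frac12$. On this event, every $r\in[r_0,(1+\varepsilon)r_0]$ satisfies $|\sqrt{r^2-S}-1|\le3\varepsilon$. Conditioning on $S$, we see that the density of $|Y|$ is at least $\varphi_1(3)/(2\varepsilon)$ on $[r_0,(1+\varepsilon)r_0]$.

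For $k\in\mathbb Z$ let $s_k=(1+\varepsilon)^k$ and $J_k=[s_kr_0,s_{k+1}r_0]$, and let $f_k$ be the density of $s_kY$. By the previous paragraph,
$$f\precsim\sum_k\varepsilon s_k\Big(\sup_{J_k}g\Big)f_k$$
at every point other than the origin. Hence $\Gamma_\mu(w)\precsim\Gamma_Y(w)\,\varepsilon\sum_k\sup_{J_k}g$. Since $g$ is unimodal,
$$\varepsilon\sum_k\sup_{J_k}g\le\varepsilon\sum_k\inf_{J_k}g+2\varepsilon\sup g\le2\,\E|X|^{-1}+\frac{2\varepsilon}D\le\frac5R .$$
With (\ref{GY}) this gives $\Gamma_\mu(w)\precsim\Gamma(w)/(\tau R)\approx n^{1/4}\Gamma(w)/\sqrt{RD}$.

\subsection{The lower estimates}

Let $v=1/(RD)$. Apply Lemma \ref{random} with $B$ the whole space, $a_j=e^{-vR^2/2}/m$, and $\xi_1,\dots,\xi_m$ independent copies of $\sqrt vZ$. Let $m\to\infty$. The law of large numbers and Fatou's lemma give
$$\Gamma_\mu(w)\ge\int\Lambda(x)e^{-\Lambda(x)}\,\E w(\sqrt vZ+vx)\,d\mu(x),\qquad\text{where now }\Lambda(x)=e^{v(|x|^2-R^2)/2}.$$
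By symmetry and convexity, $\E w(\sqrt vZ+vx)\ge\sqrt v\,\E w(Z)$. On the set $\{||x|-R|\le2D\}$, which has measure at least $\frac34$, we have $|\log\Lambda|\le4$. Therefore $\E w(Z)/\sqrt{RD}\precsim\Gamma_\mu(w)$.

It remains to show that $\sqrt n\,\Gamma(w)/R\precsim\Gamma_\mu(w)$. For $n=2$ this follows from the estimate just proved, because $\Gamma(w)\precsim\max_{|u|=1}w(u)\precsim\E w(Z)$ and $D\le R$.

Let $n\ge3$ and $a=(\E|X|^{-2})^{-1/2}\le R$, and take $Z$ independent of $X$. The vectors $|Z|X/a$ and $|X|Z/a$ have the same law. The two formulas for their density, obtained by conditioning on $|Z|$ and on $|X|$, agree at every $y\ne0$. Put $s=|X|/a$, so that $\E s^{-2}=1$. By Jensen's inequality, this density is
$$\E\big[s^{-n}\varphi(y/s)\big]\ge e^{-n\E\log s}\,\varphi(y)\ge(a/R)^n\varphi(y).$$
By (\ref{mom}), $(a/R)^n$ is bounded below by a positive absolute constant. So $\varphi$ is dominated by a mixture of dilates of $\mu$, and
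$$\Gamma(w)\precsim\E\frac a{|Z|}\;\Gamma_\mu(w)\precsim\frac R{\sqrt n}\,\Gamma_\mu(w).\qquad\square$$

\section{Examples and final remarks}

\noindent\textbf{Proof of Corollary \ref{maxima}.} For a unit vector $u$ let $w(u)=\max\{|t|^{-1}:t\in T,\ t=|t|u\}$, and let $w(u)=0$ if there is no such $t$. Then $\rho(w)=\lambda(T)$.

Let $F(x)=\max_t(\ip tx+m_t)$. By the coarea formula, $F(Z)$ has the density $\int_{\{F=v\}}|\nabla F|^{-1}\varphi\,d\sigma$. For almost every $v$ this is at most $\Gamma(w)$, which gives the upper bound.

Conversely, Theorem \ref{main} provides a polyhedron $Q$ with normals in $\{w>0\}$ and $\gamma_w(\partial Q)\approx\rho(w)$. For each facet choose the shortest $t\in T$ in the direction of its normal, and call the resulting set $T'$. Then $Q=\{F\le0\}$ for some $F=\max_{t\in T'}(\ip t\cdot+m_t)$. If $y$ lies in the relative interior of a facet with normal $u$, then $F(y+su)=s/w(u)$ for small $s>0$. The normal prisms over different facets are disjoint, so Fatou's lemma gives
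$$\liminf_{\varepsilon\to0}\ \varepsilon^{-1}\PP(0<F(Z)\le\varepsilon)\ge\gamma_w(\partial Q).$$
Finally, let $m_t\to-\infty$ for $t\notin T'$. $\square$

\medskip
\noindent\textbf{Proof of Corollary \ref{cyl}.} The normals of the $j$-th cylinder lie in a subspace $\mathcal E_j$ of dimension $d_j\le d$. Almost every normal of $Q$ lies in $\bigcup_j\mathcal E_j$. Let $w(\xi)=|\xi|$ on this union and $w=0$ elsewhere, and put $\ell=\log(N/\alpha)\ge\log5$.

Let $P_j$ be the orthogonal projection onto $\mathcal E_j$. Consider the test which rejects when $|P_jy|^2>d_j+2\sqrt{d\ell}+2\ell$ for some $j$. By the chi-square tail bound of \cite[Lemma 1]{LM}, it has $\E\phi(Z)\le Ne^{-\ell}=\alpha$. If $\xi\in\mathcal E_j$, then $|P_j(Z+\xi)|^2$ has mean $d_j+|\xi|^2$ and variance $2d_j+4|\xi|^2$. Chebyshev's inequality gives $\rho_\alpha(w)^2\precsim\sqrt{d\ell}+\ell$. Both upper bounds now follow from Theorem \ref{main}.

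For sharpness, let the $\mathcal E_j$ be spanned by disjoint blocks of $d$ coordinates. Choose a block at random, and let $\xi$ have independent entries $\pm r/\sqrt d$ in that block and zeros elsewhere. Then
$$\E e^{\ip\xi{\xi'}}-1=\frac{\cosh^d(r^2/d)-1}N\le\frac{\exp\big(\min\{r^2,r^4/(2d)\}\big)-1}N .$$
Since $\log(1+\frac N{20\alpha})\approx\ell$, Lemma \ref{ingster} applies with some $r$ such that $r^2\approx\sqrt{d\ell}+\ell$. The polyhedra provided by Theorem \ref{main} have normals in $\bigcup_j\mathcal E_j$, so they are intersections of $N$ $d$-cylinders. $\square$

\medskip
\noindent\textbf{Proof of Corollary \ref{sym}.} Let $\mathcal U=\{\xi:\sum_i(e^{\xi_i^2}-1)\le\sqrt n\}$. We show that $\frac12\sup_{\mathcal U}w\le\rho(w)\le44\sup_{\mathcal U}w$, using standard arguments from the theory of sparse detection.

Let $\xi\in\mathcal U$ and $a_i=e^{\xi_i^2/4}-1$, so that $\sum a_i\le\sqrt n/4$. Let $\eta$ be obtained from $\xi/2$ by random signs and a random permutation, and let $\eta'$ be an independent copy. Comparing power series, we have $\cosh(uv)\le1+(e^{u^2}-1)(e^{v^2}-1)$. With $e_k$ the elementary symmetric polynomials, it follows that
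$$\E e^{\ip\eta{\eta'}}\le\sum_{k=0}^n\binom nk^{-1}e_k(a)^2\le\sum_{k\ge0}\frac1{k!}\Big(\frac en\Big)^k\Big(\sum_ia_i\Big)^{2k}\le e^{e/16}<\frac54 .$$
Here we used $e_k(a)\le(\sum a_i)^k/k!$ and $n!/(n-k)!\ge(n/e)^k$. Lemma \ref{ingster} gives $\rho(w)\ge w(\xi)/2$.

For the other direction let $A=\{y:\sum_ie^{y_i^2/8}\le\frac2{\sqrt3}n+\sqrt n\}$. For $u\in\R$,
$$\E e^{(Z_1+u)^2/8}=\tfrac2{\sqrt3}\,e^{u^2/6},\qquad\E e^{(Z_1+u)^2/4}=\sqrt2\,e^{u^2/2}.$$
So $\gamma(A^c)\le\sqrt2-\frac43<\frac15$ by Chebyshev's inequality. It suffices to show that $\gamma(A-\xi)\le\frac12$ for $\xi\notin44\,\mathcal U$.

If $|\xi_i|\ge4\sqrt{\log2n}$ for some $i$, then $e^{(Z_i+\xi_i)^2/8}\ge4n^2$ with probability at least $\frac12$, and we are done. Otherwise put $\eta=\xi/4$ and $\Delta=\sum_i(e^{\eta_i^2/6}-1)$. Since $\xi\notin44\,\mathcal U$, convexity gives $\Delta\ge20\sqrt n$. So the mean of $\sum_ie^{(Z_i+\eta_i)^2/8}$ exceeds the threshold in the definition of $A$ by at least $\Delta$. By the inequality $e^{3u}-1\le3e^{2u}(e^u-1)$ and the bound $\eta_i^2\le\log2n$, the variance of this sum is at most $\sqrt2\,n+6\sqrt n\,\Delta\le\Delta^2/2$. Thus $\gamma(A-\eta)\le\frac12$. As $g_A$ is even and concave, $\gamma(A-\xi)\le\frac12$ as well.

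We turn to the examples. For $p\le2$, use $\mathcal U\subset\{|\xi|\le n^{1/4}\}$ and the vector with all $\xi_i^2=\log(1+n^{-1/2})$. For $2\le p\le\log n$, use $|u|^p\le p^{p/2}(e^{u^2}-1)$ and the vector with $\lfloor\sqrt n\,e^{-p/2}\rfloor$ entries equal to $\sqrt{p/2}$. For larger $p$, use $\|\cdot\|_p\approx\|\cdot\|_\infty$. Finally, by Jensen's inequality, the largest length of a vector in $\mathcal U$ with at most $s$ nonzero coordinates is $\sqrt{s\log(1+\sqrt n/s)}$. $\square$

\medskip
We end with a remark on the scope of Theorem \ref{rot}. Its two sides need not have the same order when $D$ is much smaller than $R/\sqrt n$, and we have not determined $\Gamma_\mu(w)$ for every $w$ in that range. Neither coefficient of $\rho(w)$ can be improved, however. The upper one is attained by the Euclidean norm. The lower one is attained by $w(\xi)=|\xi_1|$, for which $\rho(w)\approx1$ and
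$$\Gamma_\mu(w)\le2\int_{\R^{n-1}}f(0,y)\,dy\approx\sqrt n\;\E|X|^{-1}\precsim\frac{\sqrt n}R .$$
So for such measures $\Gamma_\mu(w)$ is not determined by the Gaussian detection radius and the moments of $|X|$ alone.

\end{document}
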